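\documentclass{elsart}

\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\BM}{BM}

\begin{document}
\begin{frontmatter}
\title{Branchwidth versus grids: the case of all matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Duality theorems certify large branchwidth by a bramble. For graphs, and
for matroids representable over a fixed finite field, large branchwidth
also forces a concrete obstruction, namely a grid minor. Johnson,
Robertson and Seymour conjectured what the corresponding minors are for
arbitrary matroids. We prove their conjecture: every matroid of large
enough branchwidth has as a minor the uniform matroid $U_{n,2n}$, the
cycle matroid of the $n\times n$ grid, the bicircular matroid of this
grid, or the dual of the latter.
\end{abstract}
\end{frontmatter}

\section{Introduction}

A connectivity function has either a branch-decomposition of small
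width or a tangle of large order~\cite{RS91}. Amini et al.~\cite{AMNT}
and then Lyaudet, Mazoit and Thomass\'e~\cite{LMT} explained why such
duality theorems hold. Their framework provides a dual object, a
\emph{bramble}, for the branchwidth and the tree-width of every graph
and every matroid. A bramble, however, is just a consistent choice of
parts of partitions, and says little about what a structure of large
width contains.

For graphs, the grid theorem of Robertson and Seymour~\cite{RS86}
answers this question: large width forces the $n\times n$ grid $G_n$ as
a minor. For matroids, the cycle matroids $M(G_n)$ are not the only
obstructions. The uniform matroids $U_{n,2n}$ also have unbounded
branchwidth, and so do the bicircular matroids $\BM(G_n)$ and their
duals. Here a set of edges is independent in $\BM(G)$ if each of its
components contains at most one cycle. Johnson, Robertson and Seymour
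conjectured that this list is complete (see the
surveys~\cite{GGW06,GGW07b}). The purpose of this paper is to prove it.

\begin{thm}\label{th:main}
For every $n$ there is an integer $k$ such that every matroid of
branchwidth at least $k$ has a minor isomorphic to $U_{n,2n}$,
$M(G_n)$, $\BM(G_n)$ or $\BM(G_n)^*$.
\end{thm}

Thus a minor-closed class of matroids has bounded branchwidth, or
equivalently bounded tree-width~\cite{HW}, exactly when it omits a
member of each of these four families.

The closest earlier result is due to Geelen, Gerards and
Whittle~\cite{GGW07}. They prove that large branchwidth forces
$M(G_n)$, $U_{2,n+2}$ or $U_{n,n+2}$ as a minor, which settles the case
of matroids representable over a fixed finite field. The last two
matroids have bounded branchwidth, so they are not obstructions in
general. Theorem~\ref{th:main} implies this result, and its proof uses
no earlier grid theorem.

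We fix a basis and handle the matroid as if it were a matrix, using
only rank inequalities which hold in all matroids. This is Schrijver's
point of view of linking systems~\cite{Sch}. We first build a long
sequence of small connected pieces which are highly connected to a
bounded set. The induction on this connectivity, and the word
\emph{necklace}, come from the proof by Geelen and Joeris~\cite{GJ} of
the grid theorem for graphs. Our augmenting paths are the blocking
sequences of~\cite{GGK}. Ramsey's theorem then makes the sequence
homogeneous, and we look for a chain of half graphs in its fundamental
graph, much as Geelen, Kwon, McCarty and Wollan~\cite{GKMW} do for
vertex-minors. Finally, a rank count shows that such a chain either
contains a large uniform minor or behaves, up to duality, like a
quasi-graphic matroid~\cite{GGW18} on a grid. The very last step is
close in spirit to the Ramsey theorem for biased graphs of Nelson and
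Park~\cite{NP}.

Section~\ref{sec:rows} sets up the matrix language.
Section~\ref{sec:necklaces} introduces necklaces, and
Section~\ref{sec:growing} shows that they exist with any prescribed
rank. Section~\ref{sec:patterns} turns them into chains, and
Section~\ref{sec:grids} finds the grids.

\section{Rows and columns}
\label{sec:rows}

We follow~\cite{Ox} for matroid terminology, and write $A+a$ for
$A\cup\{a\}$. Let $M$ be a matroid on $E$. Its branchwidth is that of
the connectivity function $\lambda_M(A)=r(A)+r(E\setminus A)-r(E)$. Its
\emph{pathwidth} is the least $w$ such that $E$ has a linear order whose
initial segments $A$ all satisfy $\lambda_M(A)\le w$. A set $S$ is
\emph{well-linked} if $\lambda_M(A)\ge\min(|S\cap A|,|S\setminus A|)$
for all $A\subseteq E$. Subsets of well-linked sets are well-linked. We
use two known results.
\begin{itemize}
\item (Oum and Seymour~\cite{OS}) For every $N$, every matroid of large
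enough branchwidth has a well-linked set of size $N$.
\item (Tutte~\cite{Tu}) If $A$ and $A'$ are disjoint, then $M$ has a
minor $M'$ on $A\cup A'$ with
$\lambda_{M'}(A)=\min\{\lambda_M(Z)\;;\;A\subseteq Z\subseteq
E\setminus A'\}$.
\end{itemize}

A \emph{based matroid} is a matroid $M$ with a basis $B$. The elements
of $B$ are the \emph{rows} and the others are the \emph{columns}. For a
set $X$ of rows and a set $Y$ of columns, let
\[
\rho(X,Y)=r((B\setminus X)\cup Y)-|B\setminus X|.
\]
Passing to $M^*$ with the basis $E\setminus B$ exchanges rows and
columns and keeps $\rho$. The \emph{fundamental graph} $\Gamma$ joins a
row $x$ to a column $y$ when $\rho(\{x\},\{y\})=1$, and adjacency refers
to $\Gamma$ by default. A set $J$ is \emph{nonsingular} if $B\triangle
J$ is a basis. To \emph{pivot} on $J$ is to replace $B$ by $B\triangle
J$. The following facts are standard consequences of submodularity.
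\begin{itemize}
\item[(R1)] The functions $\rho(X,\cdot)$ and $\rho(\cdot,Y)$ are the
rank functions of a minor of $M$ and of a minor of $M^*$. We speak of
rank, independence and spanning \emph{on} $X$, or on $Y$. If a set spans
an element on $X$, it does so on every subset of $X$, and likewise for
$Y$.
\item[(R2)] If no edge joins $X$ to $Y'$, then $\rho(X\cup X',Y\cup
Y')\ge\rho(X,Y)+\rho(X',Y')$. A set which induces a graph with exactly
one perfect matching is nonsingular.
\item[(R3)] If $X'$ and $Y'$ are nonempty and
$\rho(X+x,Y+y)=\rho(X,Y)$ for all $x\in X'$ and $y\in Y'$, then
$\rho(X\cup X',Y\cup Y')=\rho(X,Y)$.
\item[(R4)] After a pivot on $J$, two elements $u,v$ are adjacent if and
only if $J\triangle\{u,v\}$ was nonsingular. If $X$ and $Y$ avoid $J$,
the new value of $\rho(X,Y)$ is
\[
\rho(X\cup(J\cap B),Y\cup(J\setminus B))-|J|/2.
\]
It thus changes by at most $|J|/2$, and does not change if one of $X$
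and $Y$ has no neighbour in $J$.
\end{itemize}
In particular, pivoting on the middle edge of an induced path $a,u,v,b$
makes $a$ and $b$ adjacent.

For $Z\subseteq E$, the based minor $M[Z]$ is obtained by contracting
the rows and deleting the columns outside $Z$. This just restricts
$\rho$, and every minor of $M$ has this form for some basis. For
disjoint sets $A$ and $A'$, let
\[
\lambda(A,A')=\lambda_{M[A\cup A']}(A)
=\rho(A\cap B,A'\setminus B)+\rho(A'\cap B,A\setminus B).
\]
Pivots inside $A\cup A'$ do not change this value. The function
$\lambda(\cdot,A')$ is again a rank function, and the statement on
spanning in (R1), as well as (R3), hold for $\lambda$.

\emph{From now on, $n$ is fixed and $\mathcal M$ is a class of matroids
of unbounded branchwidth, closed under isomorphism, minors and duality,
which does not contain $U_{n,2n}$.} Our constructions depend on a length
$N$. We say \emph{bounded} for a quantity with an upper bound
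independent of $N$, and \emph{large}, \emph{long} or \emph{many} for one
which tends to infinity with $N$.

\begin{lem}\label{lem:fold}
In a based matroid $M\in\mathcal M$, let $Z$ be the disjoint union of a
set $W$ and many sets $T_i$ of bounded size. Suppose that $Z$ has a
linear order in which $\lambda(A\cap W,Z\setminus A)$ and
$\lambda(A,W\setminus A)$ are bounded for all initial segments $A$. Then
$M[Z']$ has bounded pathwidth for some union $Z'$ of $W$ and many of the
$T_i$.
\end{lem}
\begin{pf}
Number the elements of each $T_i$, and call elements with the same
number \emph{copies}. By Ramsey's theorem, we can keep many sets
$T_1,T_2,\dots$ of the same size $c$ so that, for $k\le2n$, the based
minor and the order on $T_{i_1}\cup\dots\cup T_{i_k}$ do not depend on
$i_1<\dots<i_k$.

We have $\lambda(T_{\le i},T_{>i})\le 2nc$. Otherwise $i>2n$, and some
$n$ copies in $T_{\le i}$ form a nonsingular set with $n$ elements of
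$T_{>i}$. Any $n$ of these $i$ copies then do so, which gives a
$U_{n,2n}$ minor.

Give each element of $T_i$ the index $i$. Give each element of $W$ the
index of the closest preceding element outside $W$, or $1$ if there is
none. Suppose that $x\in T_a$ and $y\in T_b$, with $a\le i<b$, have only
elements of $W$ between them. Then $a\in\{1,i\}$. Indeed, otherwise the
copies of $x$ in $T_{a-1}$ and $T_{a+1}$ lie on opposite sides of $x$,
and on the same side of $y$ as $x$, so one of them lies between $x$ and
$y$. Hence the elements of index at most $i$ form a bounded number of
intervals.

Now sort by index, breaking ties by the old order. A new initial
segment $A$ and its complement $A'$ are unions of a bounded number of
old intervals. By subadditivity, $\lambda(A\cap W,A')$ and
$\lambda(A,A'\cap W)$ are bounded. Moreover $\lambda(A\setminus
W,A'\setminus W)\le 2nc+c$, so $\lambda(A,A')$ is bounded.
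\hfill\strut\qed
\end{pf}

\section{Necklaces}
\label{sec:necklaces}

A \emph{necklace} of \emph{width} $w$ is a sequence
$(K,Q_1,\dots,Q_N,L)$ of disjoint sets in a based matroid, where $K$
consists of $w$ columns, $L$ consists of $w$ rows, $K\cup L$ is
nonsingular, and
\[
\lambda(K\cup Q_{\le i},Q_{>i}\cup L)=w\quad\text{for all }i.
\]
The sets $Q_i$ are the \emph{beads}, and $Q_I$ is the union of those
with index in $I$. Let $\Gamma'$ be the fundamental graph after a pivot
on $K\cup L$. By (R4), the displayed condition says exactly that a row
of a bead has no $\Gamma$-neighbour in a later bead and no
$\Gamma'$-neighbour in an earlier bead. A bead is \emph{connected} if it
induces a connected subgraph of $\Gamma\cup\Gamma'$. The \emph{rank} of
a set $A$ of bead elements is $\mu(A)=\lambda(A,K\cup L)$.

\begin{lem}\label{lem:necklace}
Consider a necklace of width $w$.
\begin{itemize}
\item[(i)] Let $A$ be a set of bead elements and $v$ another bead
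element. If $v$ has no neighbour in $A$ in one of $\Gamma$ and
$\Gamma'$, then $K\cup L$ spans $v$ on $A$. This applies when the bead
of $v$ precedes, or follows, all beads meeting $A$.
\item[(ii)] If $A,A'$ are disjoint and $k$ connected beads contained in
$A\cup A'$ meet both sets, then $\lambda(A,A')\ge k/4-w$.
\end{itemize}
\end{lem}
\begin{pf}
For (i), if $v$ has no $\Gamma$-neighbour in $A$, it has rank zero on
$A$. If $v$ is, say, a row with no $\Gamma'$-neighbour in $A$, then
$\rho(L+v,K\cup(A\setminus B))=w$, and (R1) applies.

For (ii), choose in each of the $k$ beads an edge between $A$ and $A'$.
At least $k/4$ of these edges lie in the same graph and have their row
on the same side. By (R2), their rows and columns have rank at least
$k/4$ for the corresponding basis. The ranks for the two bases differ by
at most $w$.
\hfill\strut\qed
\end{pf}

Necklaces are obtained from a looser structure. An \emph{$m$-comb} in a
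based matroid $M$ is a triple $(Z,H,S)$ with $H,S\subseteq Z$ such that
\begin{itemize}
\item $M[Z]$ has bounded pathwidth and $H$ has bounded size;
\item $S$ is large and well-linked in $M$;
\item for some bounded $q$, every $A\subseteq Z\setminus H$ with $|A\cap
S|\ge q$ satisfies $\lambda(A,Z\setminus A)\ge m$.
\end{itemize}
Thus $\mathcal M$ \emph{has $m$-combs} if, for one choice of the three
bounds, its members contain such triples with $S$ arbitrarily large. A
necklace is \emph{supported} if its beads contain elements $s_i\in Q_i$
which form a well-linked set of the whole matroid.

\begin{lem}\label{lem:beads}
If $\mathcal M$ has $m$-combs, then its members contain long supported
necklaces of bounded width with connected beads in which, for some
bounded $q$, the union of any $q$ beads has rank at least $m$.
\end{lem}
\begin{pf}
We work in $M[Z]$ for an $m$-comb $(Z,H,S)$. Its order gives a long
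nested sequence of sets of connectivity at most some bounded $w$, whose
successive differences meet $S$ and avoid $H$. Cut it into many long
runs. If in each run some set between the first and the last has
connectivity less than $w$, take such a set in every other run and start
again with $w-1$. We end with a long sequence
$A_0\subset\dots\subset A_N$, with the same properties, of sets of
connectivity exactly $w$, such that no set between $A_0$ and $A_N$ has
smaller connectivity.

By Tutte's theorem, we can change the basis inside $Z$ so that
$\lambda(A_0,Z\setminus A_N)=w$. Choose $K\subseteq A_0$ and $L\subseteq
Z\setminus A_N$ with $|K|=|L|=\lambda(K,L)=w$. Both are bases of
$M[K\cup L]$, so after a pivot inside $K\cup L$, the set $K$ consists of
columns and $L$ of rows. We obtain a necklace with beads
$Z_0=A_0\setminus K$, $Z_i=A_i\setminus A_{i-1}$ for $1\le i\le N$, and
$Z_{N+1}=Z\setminus(A_N\cup L)$.

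Choose $s_i\in S\cap Z_i$ for $1\le i\le N$. Say that $i<k$ are
\emph{tied} if $\Gamma\cup\Gamma'$ has a path from $s_i$ to $s_k$ inside
$Z_i\cup\dots\cup Z_k$. Ramsey's theorem gives two cases.
\begin{itemize}
\item Many indices are pairwise tied. Group them $q$ by $q$, in order.
For a group extending from $i$ to $k$, let $Q$ be the component of
$Z_i\cup\dots\cup Z_k$ which contains its $q$ chosen elements. By
Lemma~\ref{lem:necklace}(i), $\mu(Q)=\lambda(Q,Z\setminus Q)\ge m$.
These components are the new beads.
\item Many indices are pairwise not tied. For each of them, let $Q_i$ be
the component of $Z_i$ containing $s_i$, and let $I$ consist of $q$ such
indices. If $v\in Z_j\setminus Q_I$ had neighbours in $Q_I$ in both
$\Gamma$ and $\Gamma'$, they would lie in sets $Q_i$ and $Q_k$ with
$i<j<k$, and $i,k$ would be tied. So again
$\mu(Q_I)=\lambda(Q_I,Z\setminus Q_I)\ge m$.
\hfill\strut\qed
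\end{itemize}
\end{pf}

\begin{lem}\label{lem:shrink}
In Lemma~\ref{lem:beads}, we may also require that the beads have
bounded size and that the union of any $m$ beads has rank at least $m$.
\end{lem}
\begin{pf}
Call an edge \emph{common} if it belongs to both $\Gamma$ and $\Gamma'$.
Consider a pivot on a common edge inside a bead $Q$. The set $K\cup L$
stays nonsingular, so we still have a necklace. By (R4), both graphs are
unchanged inside every other bead. The components of $\Gamma[Q]$ are
those of the matroid $M[Q]$, so they are unchanged. The same holds for
$\Gamma'[Q]$, and $Q$ stays connected. For a set $A$ of elements of
other beads, $\mu(A\cup Q)$ is unchanged. So is $\mu(A)$ if $A$ lies
entirely before or entirely after $Q$, because then
$\mu(A)=\lambda(A,K\cup L\cup Q)$ by Lemma~\ref{lem:necklace}(i).

We claim that after such pivots in a bead $Q=Q_i$, some connected set
$U\subseteq Q$ of bounded size contains $s_i$ and satisfies
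$\mu(U)=\mu(Q)$. Choose $Y\subseteq Q$ of size at most $2w+1$ with
$s_i\in Y$ and $\mu(Y)=\mu(Q)$, and start with $U=\{s_i\}$. Take a
shortest path from $U$ to $Y\setminus U$ in $(\Gamma\cup\Gamma')[Q]$. It
has at most $3w$ edges which lie only in $\Gamma$. Otherwise $w+1$ of
them would form an induced matching, of rank $w+1$ for one basis and
zero for the other, contrary to (R4). The same holds for $\Gamma'$.

Hence, if its length exceeds some bound, the path has three consecutive
common edges $au,uv,vb$ with $u$ and $v$ at distance at least two from
$U\cup Y$. Pivoting on $\{u,v\}$ shortens the path, and changes neither
$\mu(Y)$ nor the graphs on $U$. Once the path has bounded length, we add
it to $U$. After at most $2w$ additions we have $Y\subseteq U$, which
proves the claim.

We now select beads from left to right and replace each by such a set
$U$. Suppose that $k$ beads have been selected. Any $q$ later beads
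still have rank at least $m$. So a union of selected beads of rank less
than $m$ spans fewer than $q$ later beads. Skipping at most $q2^k$
beads, we find one which is spanned by no such union, and we select it.
By the first paragraph, it keeps this property when it is shrunk and
when later beads are shrunk. Any $m$ selected beads thus have rank at
least $m$.
\hfill\strut\qed
\end{pf}

\section{Growing combs}
\label{sec:growing}

This is the only section which uses the branchwidth of $\mathcal M$.

\begin{thm}\label{th:combs}
The class $\mathcal M$ has $m$-combs for every $m$.
\end{thm}
\begin{pf}
For $m=0$, apply Lemma~\ref{lem:fold} with $W=\emptyset$ to the
singletons of a large well-linked set.

Suppose that $\mathcal M$ has $m$-combs, and take a necklace given by
Lemma~\ref{lem:shrink} in a matroid $M$ on $E$. By Ramsey's theorem, we
may assume that one set $H\subseteq K\cup L$ of size $m$ satisfies
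$\lambda(H,Q_J)=m$ whenever $|J|\ge m$. Fix a target length $N'>m$. By
Lemma~\ref{lem:necklace}(ii), it is enough to find an element $z$ and a
set $Z$, containing $H+z$ and $N'$ chosen beads, such that $M[Z]$ has
pathwidth bounded independently of $N'$ and
\begin{itemize}
\item[$(*)$] no $A\subseteq Z\setminus(H+z)$ with $\lambda(A,Z\setminus
A)\le m$ contains $m+1$ chosen beads.
\end{itemize}

\smallskip\noindent\emph{Inert elements.}
We maintain a large set $I$ of indices, which initially contains all of
them. An element $u\notin H\cup Q_I$ is \emph{inert} if
$\lambda(H+u,Q_I)=m$. We can make any $u\notin H$ inert by shrinking
$I$. Indeed, drop the bead containing $u$, if any, and apply Ramsey's
theorem to the values $\lambda(H+u,Q_J)$ with $|J|=m+1$. If they all
equal $m$, then $u$ is inert. If they all equal $m+1$, we are done with
$z=u$ and $Z=(H+u)\cup Q_I$. The number of such shrinkings will not
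depend on the initial length, so we may assume that $|I|\ge N'$
throughout.

For an inert $u$ and any $v\notin H+u$, draw an \emph{arc} $u\to v$ if
\[
\lambda(H+u,Q_I+v)=m+1.
\]
No arc enters $Q_I$. If $J\subseteq I$ and $|J|\ge m$, then $Q_J$ spans
$Q_I$ on $H+u$. So when $I$ is replaced by $J$, the element $u$ stays
inert and keeps the same outgoing arcs. By (R3), if $A$ consists of
inert elements and sends no arc to a set $A'$ disjoint from $H\cup A$,
then
\begin{equation}\label{eq:noarc}
\lambda(H\cup A,Q_I\cup A')=m.
\end{equation}

\smallskip\noindent\emph{The search.}
We build a list of inert elements, divided into consecutive directed
paths, and we \emph{record} some of the beads which leave $I$. The
elements of recorded beads are kept inert. To start, make $m+1$ of the
elements $s_i$ inert and list them as one-element paths. The
\emph{parent} of an element is its earliest in-neighbour in the list,
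and the parent of a path is that of its first element.

A \emph{target} is an unlisted element outside $H\cup Q_I$ which is not
inert or belongs to a recorded bead. Some target can be reached from the
list. Otherwise the set $A$ of reachable elements is inert, and
\eqref{eq:noarc} gives $\lambda_M(H\cup A)=m$. This is impossible, since
both $H\cup A$ and its complement contain more than $m$ of the $s_i$.

At stage $j$, we append to the list a directed path $P_j$ of unlisted
elements which starts at an out-neighbour of the list and ends at a
target $t$. We take it as short as possible and, subject to this, with
its parent as early as possible. If $t$ belongs to a recorded bead, call
this bead $\sigma(j)$. Otherwise shrink $I$ to make $t$ inert. As $t$
was not inert before, it now sends an arc to a bead which has just left
$I$. Record this bead, call it $\sigma(j)$, and make its elements inert.

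Extend the order of the list by putting the unlisted elements of
recorded beads at the end. An arc is \emph{forward} if its tail precedes
its head. The choice of the paths gives three facts.
\begin{itemize}
\item[(F1)] If $v$ belongs to a path and is not its first element, the
only forward arc into $v$ comes from its predecessor.
\item[(F2)] Let $v$ belong to a recorded bead, with its parent $p$ in a
path $P_i$ which precedes $v$. Then $p$ is one of the last two elements
of $P_i$. Every path between $P_i$ and $v$ has a single element, whose
parent is not after $p$.
\item[(F3)] Let $v$ be the first element of a path, with parent $p\in
P_i$. Then $v$ sends no arc to an element of $P_i$ more than two steps
after $p$, and none to an element of a later path other than its first
two.
\end{itemize}
Fact (F1) holds because the paths are shortest. For (F2), no element
which is inert while the bead of $v$ is in $I$ sends an arc to $v$. So
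either this bead was recorded at stage $i$ and $p$ is the last element
of $P_i$, or $v$ was already a target at stage $i$. In both cases, $v$
alone is a candidate path at each later stage until it is listed. For
(F3), paths appended after $v$ or with $v$ are covered by (F1). For any
other path under consideration, an excluded arc would give a shorter
candidate, ending at $v$ if $v$ was then a target and passing through
$v$ if not.

\smallskip\noindent\emph{A ray or a star.}
Let $N''$ be large in terms of $N'$. After enough stages, there are
$j_1<\dots<j_{N''}$ such that each $\sigma(j_{a+1})$ is recorded after
stage $j_a$, and one of the following holds.
\begin{itemize}
\item (Ray) The paths $P_{j_a}$ belong to a sequence of paths in which
each path but the first has its parent in the preceding one.
\item (Star) The paths $P_{j_a}$ have their parents in one path $P$.
\end{itemize}
To see this, note for each stage the path containing its parent and the
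stage at which its bead was recorded. Each bead equals $\sigma(j)$ for a
bounded number of $j$. An infinite sequence of such data therefore has
an infinite ray or star as above. There are finitely many possibilities
at each stage, so by K\"onig's lemma a number of stages depending only
on $N''$, $m$ and the size of the beads is enough.

In both cases we define disjoint sets $W$ and $T_a$, and an order on
their union. We check that, for each initial segment, the arcs which
leave it and have an end in $W$ are covered by a bounded number of
elements. By \eqref{eq:noarc}, Lemma~\ref{lem:fold} then applies.
\begin{itemize}
\item For a ray, let $W$ be the union of its paths, let $z$ be the first
element of $W$, and let $T_a=\sigma(j_a)\setminus W$. Keep the order.
Among the first elements of the paths of the ray, only the earliest one
after the segment can receive an arc from the segment. Other forward
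arcs into $W$ come from a predecessor. In (F2), at most one path of the
ray lies between $P_i$ and $v$. So a forward arc from $W$ to $v\in T_a$
starts at one of the last three elements of $W$ before $v$.
\item For a star, let $W$ consist of $P$ and of the paths $P_{j_a}$
without their first two and last two elements. Let $z$ be the first
element of $P$, and let $T_a=(P_{j_a}\cup\sigma(j_a))\setminus W$. Move
the first element of each $P_{j_a}$ just after its parent. By
(F1)--(F3), every forward arc with an end in $W$ enters $z$, leaves one
of the last two elements of $P$, or jumps over at most two elements of
$W$.
\end{itemize}
Lemma~\ref{lem:fold} gives $N'$ of the sets $T_a$ whose union $Z$ with
$W\cup H$ has bounded pathwidth. We choose the corresponding beads
$\sigma(j_a)$.

It remains to check $(*)$. Suppose that $A$ violates it. Let
$\sigma(j_a)$ be the first of $m+1$ chosen beads in $A$, and let $Q_J$
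be the union of the other $m$. At the end of stage $j_a$ we had
$J\subseteq I$. So if $u\in Z\setminus A$ was listed by then and $u\to
v$, we have $\lambda(H+u,Q_J+v)=m+1$, and thus $v\notin A$. But $z$
reaches $\sigma(j_a)$ inside $Z$ along arcs whose tails were listed by
then. Since $z\notin A$, this is a contradiction.
\hfill\strut\qed
\end{pf}

\section{Patterns}
\label{sec:patterns}

A \emph{pattern} consists of a finite set $\Sigma$ of \emph{letters}, a
finite set $F$, and a based matroid $M_I\in\mathcal M$ on
$F\cup(\Sigma\times I)$ for each finite $I\subset\mathbb Q$. We call
$(a,\tau)$ the \emph{copy} of $a$ at \emph{time} $\tau$, and require
that
\begin{itemize}
\item $M_I=M_{I'}[F\cup(\Sigma\times I)]$ whenever $I\subseteq I'$;
\item increasing bijections between sets of times induce isomorphisms of
based matroids which fix $F$ (\emph{homogeneity});
\item no row is adjacent to a column with a later time.
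\end{itemize}
Each letter is thus a row letter or a column letter. Dualising and
reversing time gives a pattern again. A pattern is \emph{anchored} if
$F=K\cup L$ and the sets $\Sigma\times\{\tau\}$, $\tau\in I$, are always
the beads of a necklace with these ends.

Suppose that $\mathcal M$ has based matroids on
$F\cup(\Sigma\times\{1,\dots,N\})$ satisfying the third condition, for
all $N$. By Ramsey's theorem and K\"onig's lemma, we can \emph{extract}
a pattern all of whose matroids occur on subsequences of these.

Let $X$ be a set of rows with no time in some open interval. The copies
of a column letter in this interval form a uniform matroid on $X$. Its
rank is less than $n$, so any $n$ of these copies span the others. The
same holds with rows and columns exchanged.

For $A\subseteq\Sigma$, let $\omega(A)$ be the maximum of $\rho(X,Y)$
over sets of copies of letters of $A$ such that all of $Y$ is earlier
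than all of $X$. It is attained as soon as $X$ and $Y$ contain $n$
copies of each letter. In an anchored pattern, the \emph{rank} $\mu(A)$
is the rank of the set of all copies of the letters of $A$. Each letter
has rank less than $n$. By Lemma~\ref{lem:necklace}(i), $\omega(A)$ is
at most the rank of the row letters of $A$.

Two letters are adjacent in the \emph{letter graph} if they have
adjacent copies. This edge is \emph{long} if each copy of the column
letter is adjacent to each later copy of the row letter. Otherwise it is
\emph{short}, and two copies are adjacent exactly when they have the
same time. Choosing times one after the other, we can \emph{lift} an
induced path of the letter graph to an induced path of copies, within
any interval of time. A \emph{chain} is a pattern whose letter graph is
a path with only long edges.

\begin{thm}\label{th:chains}
There are chains with arbitrarily many letters.
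\end{thm}

For the rest of this section, we suppose that this is false.

\begin{lem}\label{lem:clique}
There is an integer $t$ such that no fundamental graph of a member of
$\mathcal M$ has an induced subdivision of $K_t$ whose branch vertices
are rows.
\end{lem}
\begin{pf}
Suppose not. Pivots shorten each subdivided edge to a single column. We
thus obtain matroids with an arbitrarily large basis, any two elements
of which form a triangle with some column. Name the basis elements
$(i,j)$, with $i\le l$ and $j\le N$. Let $r_i^N=(i,N)$, let $r_i^j$ be
the column of the pair $(i,j),(i,j+1)$ for $j<N$, and let $c_i^j$ be the
column of the pair $(i,j),(i+1,j)$.

The $r_i^j$ form a new basis. A hyperplane which contains one element of
a triangle and misses another also misses the third. So for this basis,
by downward induction on $j$, the minimal set spanning $(i,j)$ is
$\{r_i^{j'}\;;\;j'\ge j\}$. For the same reason, $c_i^j$ is adjacent
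exactly to the $r_i^{j'}$ and $r_{i+1}^{j'}$ with $j'\ge j$. Letting $N$
grow, we extract a chain with $2l-1$ letters, for any $l$.
\hfill\strut\qed
\end{pf}

\begin{lem}\label{lem:star}
There is a function $\phi$ such that, in any anchored pattern, if $A$ is
a connected set of letters of rank at most $s$, then $A$ and its
neighbours together have rank at most $\phi(s)$.
\end{lem}
\begin{pf}
By duality, it is enough to bound the rank of the column letters outside
$A$ which are adjacent to $A$. Suppose that it is huge in terms of $s$,
$t$ and $n$. Starting from the column letters of $A$, add these letters
one by one, always increasing the rank as much as possible. The
increments are non-increasing and less than $n$. So some consecutive
letters $v_1,\dots,v_{t+s}$ have the same increment $d>0$. If $A_0$ is
the set reached just before $v_1$, each $v_i$ alone adds exactly $d$ to
the rank of $A_0$.

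Among the copies at positive times, choose a $\mu$-basis of $A_0$ and
extend it to a $\mu$-basis $Y$ of $A_0\cup\{v_1,\dots,v_{t+s}\}$. It has
$d$ copies of each $v_i$. The fundamental circuit in $Y$ of a copy of
$v_i$ at a negative time contains one of these, say $h_i$, and no copy
of another $v_j$. By homogeneity, the same $h_i$ works for all negative
times.

Pivot on $Y\cup L'$, where $L'\subseteq L$ makes this set nonsingular.
As $L'$ spans $L$ on the columns spanned by $Y$, these fundamental
circuits now give the adjacencies to the rows $Y$. Let
$A^+=A\cup\{v_1,\dots,v_{t+s}\}$. Among the copies of $A^+$ at negative
times, $h_i$ is adjacent exactly to those of $v_i$. Rows at negative
times had no neighbour in $Y$, so the pattern is unchanged at negative
times. We now use only these times.

Let $s'=\omega(A^+)\le s$. Fix a nonsingular set of copies of $A^+$ made
of $s'$ columns followed by $s'$ rows. We may assume that it contains no
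copy of $v_1,\dots,v_t$. Give each pair $e=ij$ with $i<j\le t$ its own
window of time. In this window, place a copy $J_e$ of the nonsingular
set. Between its columns and its rows, place the union $Z_e$ of $2s'+1$
successive lifts of an induced path from $v_i$ to $v_j$ through $A$.

Pivot on the sets $J_e$, from the last window to the first. When we
treat $J_e$, the rows $h_1,\dots,h_t$ and the rows of earlier windows
have no neighbour in it, so their ranks on the other columns do not
change. For a row $x\in Z_e$ and a column $y$ of an earlier window,
$J_e+x+y$ is singular by the definition of $s'$. Hence after this pivot
$Z_e$ has no neighbour in the earlier windows, and the remaining pivots
do not affect its adjacencies.

Moreover, $Z_e$ still contains a path from a copy of $v_i$ to a copy of
$v_j$. Otherwise some partition of $Z_e$ separating these copies would
have $\lambda$-value zero after the pivot, and thus at most $2s'$ before
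it. But each lift had an edge across this partition, which gives a value
at least $2s'+1$ by (R2). Take a shortest such path in each $Z_e$. With
$h_1,\dots,h_t$, these paths contradict Lemma~\ref{lem:clique}.
\hfill\strut\qed
\end{pf}

\begin{lem}\label{lem:short}
In an anchored pattern, let $c_1,r_1,\dots,c_l,r_l$ be an induced path
of the letter graph in which all the edges $c_ir_i$ are short. Then its
lifts have rank at most $\phi(2n)$.
\end{lem}
\begin{pf}
We first show that $\Gamma$ and $\Gamma'$ agree on a row $x$ and a
column $y$ whose letters are not joined by a long edge. Let $X$ consist
of $n$ copies of the letter of $x$, later than $x$ and $y$. Then $y$ has
no neighbour in $X$, the set $X$ spans $x$ on $K$, and $L$ spans $X$ on
$K+y$.
\begin{itemize}
\item If $xy\notin\Gamma$, then $X$ spans $x$ on $K+y$. So does $L$, and
$xy\notin\Gamma'$.
\item If $xy\in\Gamma$, then by (R2), $K$ does not span $y$ on $X+x$.
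Hence $\rho(L+x,K+y)=\rho(L\cup X+x,K+y)=|K|+1$, and $xy\in\Gamma'$.
\end{itemize}

Let $Q_1,\dots,Q_N$ be successive copies of a given lift, and let $J$ be
their union. These are the beads of a necklace. In both $\Gamma$ and
$\Gamma'$, the copies of the edges $c_ir_i$ form the only perfect
matching of $J$, as one sees by considering $c_1,c_2,\dots$ in turn. So
$J$ and $J\cup K\cup L$ are nonsingular, and pivoting on $J$ gives a
necklace again. The rank of a bead is unchanged, since by
Lemma~\ref{lem:necklace}(i) it is its connectivity in $M[J\cup K\cup
L]$.

Remove from $J$ the copies of $c_i$ and $r_j$ in one bead, where $i\le
j$. What remains had exactly one perfect matching in $\Gamma$, because
each bead has as many rows as columns and rows have no neighbours in
later beads. So these two copies are adjacent after the pivot. We can
therefore extract an anchored pattern in which $\{c_1,r_l\}$ is
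connected and adjacent to all other letters. Lemma~\ref{lem:star} gives
the bound.
\hfill\strut\qed
\end{pf}

\begin{lem}\label{lem:eliminate}
Suppose that the letter graph of a pattern is a path with consecutive
letters $a,u,v,b$, where $au$ is long and $uv$ is short. Then there is a
pattern whose letter graph is obtained by replacing $au,uv,vb$ by a long
edge $ab$, the other edges keeping their kind.
\end{lem}
\begin{pf}
Discard $F$. By duality, assume that $a$ is a column letter. Pivot on
the pairs of copies of $u$ and $v$ at all integer times of a long
interval, and discard the copies of these two letters. No edge joins two
of these pairs. By (R4), only adjacencies between a copy of $a$ and a
copy of $b$ can change, and only the pairs adjacent to both matter.

We choose integers $p_1<p_2<\cdots$ with gaps at least two. The $i$-th
new block takes the letters on the side of $a$ at time $p_i+1/3$. If
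$vb$ is short, it takes those on the side of $b$ at time $p_i+1$. At
most one pair then matters, and $a$ in block $i$ is adjacent to $b$ in
block $j$ exactly when $i\le j$.

Suppose that $vb$ is long. By homogeneity, the final adjacency between a
copy of $a$ and a later copy of $b$, at non-integer times, is a function
$\epsilon(k)\in\{0,1\}$ of the number $k$ of integers between them. If
$\epsilon(k)=0$ then $\epsilon(k+1)=1$, since the last pivot is on the
middle edge of an induced path. By Ramsey's theorem, we can choose many
$p_i$ so that $\epsilon(p_j-p_i)$ is the same for all $i<j$. Then, for
some $\eta\in\{0,1\}$, we have $\epsilon(p_j-p_i+\eta)=1$ for all $i<j$.
Let block $i$ take the letters on the side of $b$ at time
$p_i+\eta+2/3$.

In both cases, $a$ in block $i$ is adjacent to $b$ in block $j$ if
$i<j$, and is not if $i>j$. We extract the required pattern.
\hfill\strut\qed
\end{pf}

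\begin{pf*}{PROOF OF THEOREM~\ref{th:chains}.}
By Theorem~\ref{th:combs} and Lemma~\ref{lem:shrink}, we can extract for
every $m$ an anchored pattern with connected beads and $\mu(\Sigma)\ge
m$. Its letter graph is connected by Lemma~\ref{lem:necklace}(ii).

Fix a letter $a$. Let $A_1$ be a maximal connected set containing $a$
with the same rank as $a$. Obtain $A_{i+1}$ by adding to $A_i$ its
neighbours, and then taking a maximal connected superset of the same
rank. By Lemma~\ref{lem:star}, $\mu(A_k)$ has a bound independent of
$m$. So for any $k$ we can choose $m$ such that $A_k\ne\Sigma$.

Take an induced path from $a$ to a letter outside $A_k$, and let $a_i$
be its first letter outside $A_i$, for $i\le k$. Then $a_i\in A_{i+1}$,
and by maximality $A_i$ does not span $a_i$. By homogeneity, it spans no
copy of $a_i$. Thus any choice of one copy of each $a_i$ is
$\mu$-independent.

Number the edges along the path. Let $e_1$ be the first long edge, and
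let $e_{i+1}$ be the first long edge after $e_i$ whose number has the
opposite parity. Suppose that this stops at $e_p$. Removing these edges
leaves $p+1$ subpaths, in each of which the first, third, fifth, \dots\
edges are short. By Lemma~\ref{lem:short}, each subpath contains at most
$\phi(2n)+1$ of the $a_i$. So $p$ grows with $k$.

Keep only the letters of the path from $e_1$ to $e_p$. There is an even
number of edges between $e_i$ and $e_{i+1}$, and
Lemma~\ref{lem:eliminate} removes them two by two. We obtain a chain
with $p$ edges, which is a contradiction for $k$ large enough.
\hfill\strut\qed
\end{pf*}

\section{Chains and grids}
\label{sec:grids}

We now work in a chain, and we only use copies with distinct times. A
row and a column are then adjacent exactly when their letters are
adjacent and the column is the earlier one.

\begin{lem}\label{lem:cut}
Let $x$ be a row and $y$ a later column with adjacent letters. Let $Y$
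be a set of columns, each of which is earlier than $x$ or has a letter
not adjacent to that of $x$. Let $\Omega$ consist of $n$ copies of the
letter of $x$, later than all these elements. Then $Y$ does not span $y$
on $\Omega+x$.
\end{lem}
\begin{pf}
Let $Y_0$ consist of $n$ very early copies of each letter adjacent to
that of $x$, and let $d=\rho(\Omega,Y_0)$. This is the value of $\omega$
on the letter of $x$ and its neighbours, so $\rho(\Omega+x,Y_0\cup
Y)=d$. If $Y$ spans $y$, then $\rho(\Omega+x,Y_0+y)=d$. By homogeneity,
$\rho(\Omega+x',Y_0+y')=d$ for all copies $x',y'$ of these two letters
between $Y_0$ and $\Omega$ with $x'$ earlier than $y'$. This also holds
when $y'$ is the earlier one, by the definition of $\omega$. By (R3),
all sets of such copies have $\rho$-value at most $d$. But $d+1$ copies
of each letter, alternating in time and starting with a column, form a
nonsingular set.
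\hfill\strut\qed
\end{pf}

The next lemma is the main use of the excluded uniform minor. It says
that $\omega$ exceeds its smallest possible value by less than $n$,
however long the chain is.

\begin{lem}\label{lem:excess}
If $A=\{c_0,r_1,c_1,\dots,r_l,c_l\}$ is a subpath of a chain and the
$c_i$ are column letters, then $\omega(A)<l+n$.
\end{lem}
\begin{pf}
Suppose that $\omega(A)\ge l+n$. Take sets
$R_1,C_1,R_2,C_2,\dots,R_N,C_N,\Omega$, in this order of time. Each
$R_k$ has one copy of each row letter of $A$, each $C_k$ has one copy of
each column letter, and $\Omega$ has $n$ copies of each row letter. Let
$D$ be the set of the $N$ copies of $c_0$, and let $C$ be the set of the
other $lN$ columns.

We claim that for every $D'\subseteq D$ of size at most $n$, the set
$Y_k=(C\cup D')\cap C_{\le k}$ is independent on $X_k=\Omega\cup R_{\le
k}$. Take the least $k$ for which this fails. Consider the matroid of
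the columns on $X_k$, with the independent set $Y_{k-1}$ contracted. For
each nonempty proper subset of $C_k$, some row letter is adjacent to
exactly one of its letters. By Lemma~\ref{lem:cut}, applied with the
copy of this row letter in $R_k$, this subset is not a circuit. So $C_k$
is a circuit and $C_k\subseteq Y_k$, whence $|Y_{k-1}|\le l(k-1)+n-1$.

Replace each element of $C_k$ by $n$ copies of its letter at nearby
times, and call the resulting set $C^+$. By homogeneity, any choice of
one copy of each letter in $C^+$ is a circuit of the contracted matroid.
So $C^+$ has rank $l$ in it, and
\[
\rho(X_k,Y_{k-1}\cup C^+)\le l(k-1)+n-1+l.
\]
On the other hand, no edge joins $R_{\le k}$ to $C^+$, and
$R_2\cup\dots\cup R_k$ has a unique perfect matching with $C\cap
C_{<k}$. By (R2),
\[
\rho(X_k,Y_{k-1}\cup C^+)\ge l(k-1)+\rho(\Omega,C^+)=l(k-1)+\omega(A).
\]
This contradiction proves the claim.

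Now take the matroid of $C\cup D$ on $X_N$ and contract $C$. We get a
member of $\mathcal M$ with $N$ elements and rank at most $|\Omega|$, in
which all sets of size $n$ are independent. By Ramsey's theorem, it has
a large uniform restriction of bounded rank at least $n$, and thus a
$U_{n,2n}$ minor.
\hfill\strut\qed
\end{pf}

An inner letter of a chain is \emph{thin} if $\omega$ takes the value
$1$ on this letter and its two neighbours, and \emph{thick} otherwise.

\begin{lem}\label{lem:thin}
There are chains with arbitrarily long subpaths in which all row letters
are thin.
\end{lem}
\begin{pf}
Only one edge joins two consecutive subpaths, so $\omega$ is
superadditive on them by (R2). In particular, a subpath with $2l$
letters has $\omega\ge l$.

Suppose that there are $2n$ thick letters whose successive distances are
odd and at least three. The subpath from the letter before the first one
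to the letter after the last one has an even number $2l$ of letters. It
splits into $2n$ triples, each with $\omega\ge2$, and subpaths with an
even number of letters. Hence it has $\omega\ge l+n$. After we add one
letter so that both ends are column letters, this contradicts
Lemma~\ref{lem:excess}.

So a greedy choice of such thick letters, away from the ends of the
chain, stops in fewer than $2n$ steps. By Theorem~\ref{th:chains}, there
are thus arbitrarily long subpaths with no thick row letter or no thick
column letter. In the second case, we dualise.
\hfill\strut\qed
\end{pf}

\begin{thm}\label{th:grids}
For every $k\ge2$, the class $\mathcal M$ contains $M(G_k)$ or
$\BM(G_k)$.
\end{thm}
\begin{pf}
Take a subpath $r_1,c_1,\dots,c_{l-1},r_l$ of a chain with $l>k^2$ whose
row letters $r_i$ are thin. Choose copies in $k$ successive rounds.
Round $j$ consists of two consecutive copies of each $c_i$, called
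$c_i^j$ and its \emph{twin}, followed by one copy $r_i^j$ of each $r_i$.
Let $M$ be the matroid on these copies with the elements $r_i^k$
deleted. It has rank at most $lk$.

Define a graph $G$ on $\{1,\dots,l\}\times\{1,\dots,k\}$ whose edges are
the elements of $M$. The edge $r_i^j$ joins $(i,j)$ to $(i,j+1)$, while
$c_i^j$ and its twin join $(i,j)$ to $(i+1,j)$.

We claim that an edge at a vertex $(i,j)$ is not spanned by the edges
missing this vertex. To see this, contract all rows other than
$r_i^{j-1}$ and $r_i^j$, before the deletion. An edge at $(i,j)$ is now
one of these rows or is parallel to $r_i^j$. An edge missing $(i,j)$ is
contracted, is a loop, or is an earlier column adjacent to both rows. As
$r_i$ is thin, the columns of the last kind are parallel to each other,
and they are parallel to neither row. For $j=1$ the argument is the
same, with only one row and no earlier column. This proves the claim.

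It follows that forests are independent and that circuits have no vertex
of degree one. Adding pendant edges, we also see that every connected
set $A$ of edges satisfies
\begin{equation}\label{eq:count}
r(A)\le|V(A)|+r(M)-lk\le|V(A)|.
\end{equation}

Suppose first that $k-1$ consecutive column letters are thin. Restart
with only these and their neighbours, so that $l=k$, and delete the
twins. Now $G=G_k$. Each face $\{c_i^j,c_i^{j+1},r_i^j,r_{i+1}^j\}$ has
rank three, because its two columns have rank one on the rows outside
the face. The faces are thus circuits. So the spanning tree made of the
rows and the $c_i^1$ spans $M$, and $r(M)=k^2-1$. By \eqref{eq:count},
all cycles are dependent, and $M=M(G_k)$.

Otherwise there are thick letters $c_{i_1},\dots,c_{i_k}$ with
$i_1<\dots<i_k$. Let $P$ consist of $c_i^j$ and its twin, where $c_i$ is
thick, and let $Y$ be a set of columns missing both ends of $P$. Put
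$X=\{r_i^j,r_{i+1}^j\}$ and $X'=\{r_i^{j-1},r_{i+1}^{j-1}\}$, with
$X'=\emptyset$ if $j=1$. As the row letters are thin, $X'$ spans $X$ on
$Y$, and $X$ spans all later rows on $P$. As $c_i$ is thick,
$\rho(X,P)=2$. No edge joins $X'$ to $P$, so
\[
\rho(X\cup X',Y\cup P)\ge\rho(X',Y)+2=\rho(X\cup X',Y)+2.
\]
By (R1), any union of vertex-disjoint pairs such as $P$ is independent.

Let $G'$ consist of the rows with letters $r_{i_1},\dots,r_{i_k}$ and of
the columns $c_i^j$ with $i_1\le i<i_k$, without their twins. This is a
subdivision of $G_k$ in which every cycle has an edge with a thick
letter. Suppose that a union $C$ of vertex-disjoint cycles of $G'$ is a
circuit, and choose one such edge in each cycle. By homogeneity,
replacing a chosen edge by its twin gives a circuit again, so $C$ spans
these twins. The chosen edges and their twins are independent. Adding
pendant edges from $C$, we extend them to an independent set of size
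$|V(C)|=|C|$ spanned by $C$, which is absurd.

Hence a set of edges of $G'$ with at most one cycle in each component
contains no circuit. All other sets are dependent by \eqref{eq:count}.
So $M$ restricts to $\BM(G')$, which has $\BM(G_k)$ as a minor.
\hfill\strut\qed
\end{pf}

\begin{pf*}{PROOF OF THEOREM~\ref{th:main}.}
Suppose that the matroids with none of the four minors have unbounded
branchwidth. Let $\mathcal M$ consist of these matroids and their duals.
Since $U_{n,2n}$ is self-dual, $\mathcal M$ satisfies our standing
assumptions. By Theorem~\ref{th:grids}, one of $M(G_{n+1})$,
$\BM(G_{n+1})$ and their duals has none of the four minors. This is
false, because both $G_{n+1}$ and its planar dual contain $G_n$.
\hfill\strut\qed
\end{pf*}

\section{Conclusion}

Theorem~\ref{th:main} complements the duality theorems
of~\cite{AMNT,LMT} for matroids: a bramble certifying large enough width
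always comes with a minor from one of four explicit families. We end
with three remarks on the proof.
\begin{itemize}
\item No counting of the points of a flat is needed, which is why long
lines cause no difficulty. Excluding $U_{n,2n}$ bounds the rank of a
homogeneous sequence of elements, and this replaces the finiteness of
the field.

\item The three kinds of grids are treated together up to
Section~\ref{sec:grids}. They all arise from the same fundamental graph,
and are told apart only by which letters are thin.

\item We use Ramsey's theorem and compactness freely, and we obtain no
explicit bound on $k$ in terms of $n$. We do not know whether a
polynomial bound holds.
\end{itemize}

\end{document}
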